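\documentclass[runningheads]{llncs}

\usepackage{amsmath}
\usepackage{amssymb}

\providecommand{\keywords}[1]{\par\addvspace\baselineskip
\noindent\keywordname\enspace\ignorespaces#1}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\Lin}{\mathbf{Lin}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\mainmatter

\title{The halting problem by means of\\ lifts and shadows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The halting problem by means of lifts and shadows}
\authorrunning{}
\institute{}

\maketitle

\begin{abstract}
Bodirsky and Pinsker conjectured that the constraint satisfaction problem
(CSP) of every reduct of a finitely bounded homogeneous structure is in P or
NP-complete. These problems are the shadows of amalgamation classes with
finitely many forbidden lifts. We prove that no such dichotomy can be
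effective, unless $\mathrm{P}=\mathrm{NP}$. We exhibit one finitely bounded
homogeneous structure and a computable sequence of its reducts such that each
reduct is either homomorphically equivalent to a two-element template of
linear equations or has an NP-complete CSP, and no algorithm tells which.
Unconditionally, the conjectured tractability criterion is undecidable. So
are equality of CSPs, primitive positive definability, and the property of
being a finite-domain CSP.

We also find the exact limit of decidability for shadow dualities. For a
finite structure $\mathbf D$, one can decide whether a given reduct of a
finitely bounded homogeneous structure has the same CSP as $\mathbf D$ if and
only if $\mathbf D$ has bounded width.

\keywords{homomorphism, duality, homogeneous structure, undecidability,
Constraint Satisfaction Problem}
\end{abstract}

\section{Introduction, Background and Previous Work}

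Suppose we are given a graph $H$ and asked whether $H$-coloring is hard. We
know what to do: look for a loop, and test whether $H$ is bipartite
\cite{HN}. The situation is similar for every finite template $\mathbf D$.
By the theorem of Bulatov \cite{Bul} and Zhuk \cite{Zhuk}, the problem
$\CSP(\mathbf D)$ is in P or NP-complete, and a finite search for a
polymorphism \cite{Sig} shows which case occurs.

Many natural problems have no finite template. Acyclicity of digraphs is an
example. It still has a finite description. Add a linear order to the digraph
and forbid arcs that do not go forward. The ordered digraph is a {\it lift},
and the acyclic digraphs are the {\it shadows} that remain when the order is
forgotten. Kun and Ne\v{s}et\v{r}il \cite{KN}, building on Feder and Vardi
\cite{FV}, showed that such descriptions in general admit no classification:
finitely many forbidden lifts with colored pairs express every problem in NP,
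up to polynomial equivalence. For lifts with colored vertices they determined
when the shadow is a finite-domain CSP, a situation they call a {\it shadow
duality}. They left the dualities of more general lifts open, and they
proposed to study lifts by orders and by equivalence relations.

The accepted way to tame general lifts is to require amalgamation. The lifts
are then the finite substructures of a {\it finitely bounded homogeneous}
structure, and the problem is the CSP of a {\it reduct} of that structure. The
{\it Bodirsky--Pinsker conjecture} \cite{BPP,BOP,BKOPP} says that such a CSP
is in P unless its template pp-constructs the triangle $K_3$, in which case it
is NP-complete. It is the central problem of infinite-domain constraint
satisfaction \cite{Bod}. Its best known special cases come with a procedure
that finds the complexity from the finite description of the template: the
reducts of $(\Q,<)$ \cite{BKara}, the reducts of the random graph \cite{BP},
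and the logic MMSNP \cite{BMM}. Is there such a procedure in general?

Our main result, Theorem~\ref{main}, says that there is none, even for the
reducts of one fixed structure. The reducts that satisfy the tractability
criterion are not even recursively enumerable, so no system of finite,
checkable certificates can cover them. We do not prove or refute the
conjecture itself. We show that, unlike the theorem of Bulatov and Zhuk, it
cannot hold in an effective form. Theorem~\ref{rice} extends this to a whole
family of properties of templates. Theorem~\ref{dual} identifies the finite
structures whose shadow dualities can be recognized.

The earlier general decidability results rest on the Ramsey property. Under
this assumption one can decide primitive positive definability \cite{BPT} and
compute cores \cite{FP}. Ramsey arguments also decide whether a structure
definable over $(\Q,<)$ maps to a finite one \cite{KKOT}, and they decide
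containment for guarded lifts \cite{BPR}. On the negative side, Rydval
\cite{Ryd} proved that one cannot decide whether a Datalog program solves a
finite-domain CSP. That result concerns arbitrary programs, whose problems
need not lie in the scope of the conjecture.

For a long time it seemed possible that the Ramsey property could always be
arranged by an expansion. Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BHK}
have just refuted this. Building on their example, Carnevale, Feller, Karl
and Pinsker \cite{CFKP} refuted Thomas' conjecture on reducts. We owe our
basic structure to these two papers. We use it in the form given in
\cite{CFKP}: two trees whose levels are pairs of rationals, ordered in two
different ways. The Separation Lemma of \cite{CFKP} yields infinitely many
independent parity conditions on this structure, of growing arity. Our new
step is to show that the same cancellation is governed by a {\it single}
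identity of bounded arity (Lemma~\ref{decrement}). This identity behaves like
the decrement of a counter. Finitely many schemes of linear equations can
therefore run a two-counter machine.

\section{Preliminaries}

All structures have non-empty countable domains and finite relational
signatures. The {\it arity} of a structure is the largest arity of its
relations. We write $\mathbf A\to\mathbf B$ if there is a homomorphism from
$\mathbf A$ to $\mathbf B$. The class $\CSP(\mathbf B)$ consists of the finite
$\mathbf A$ with $\mathbf A\to\mathbf B$, and we identify it with its
membership problem. If $\mathbf D$ is finite, then by compactness
$\CSP(\mathbf B)\subseteq\CSP(\mathbf D)$ holds exactly when
$\mathbf B\to\mathbf D$.

A structure $\mathbf W$ is {\it homogeneous} if every isomorphism between its
finite substructures extends to an automorphism. It is {\it finitely bounded}
if, for some $m$, a finite structure embeds into $\mathbf W$ whenever all its
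substructures with at most $m$ points do. The number $m$ and the list of these
small substructures form a {\it presentation} of $\mathbf W$. A {\it reduct}
of $\mathbf W$ is a structure on the same domain whose relations are
first-order definable in $\mathbf W$.

By a {\it template} we mean a reduct of a finitely bounded homogeneous
structure. As an input to an algorithm, a template is given by a presentation
and by formulas for its relations. Algorithms need to be correct only on
inputs that really describe templates. Every finite structure is a template,
since we may name all its points by unary relations.

In a homogeneous structure the orbit of a tuple is determined by its atomic
type. Thus the relations invariant under all automorphisms are exactly the
definable ones, and there are finitely many of each arity. From a presentation
one can list the types of $k$-tuples and store a definable relation as a set
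of types. Boolean operations and projections of such sets are computable. So
quantifier elimination is effective, and equality of definable relations is
decidable.

The CSP of a template is a shadow in the sense of \cite{KN}, with colored
tuples in place of colored pairs. Let $\mathbf B$ be a reduct of $\mathbf W$,
and let $k\geq2$ bound the arity of $\mathbf W$. A lift of $\mathbf A$ colors
each $k$-tuple by an atomic type of $\mathbf W$. It is {\it realizable} if
some homomorphism $\mathbf A\to\mathbf B$ gives every tuple its prescribed
type. By finite boundedness, a lift that is not realizable has a
non-realizable substructure of bounded size. Hence
$\CSP(\mathbf B)=\Phi(\Forb(\mathcal F'))$, where $\mathcal F'$ is the finite
set of small non-realizable lifts and $\Phi$ forgets the colors. In particular
$\CSP(\mathbf B)$ is in NP.

A {\it primitive positive} (pp) formula is an existentially quantified
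conjunction of atoms, equalities included. A {\it pp-power} of $\mathbf B$ is
a structure on some $B^k$ whose relations are pp-definable in $\mathbf B$. We
say that $\mathbf B$ {\it pp-constructs} $\mathbf A$ if $\mathbf A$ is
homomorphically equivalent to a pp-power of $\mathbf B$. This relation is
transitive, and it gives a polynomial reduction of $\CSP(\mathbf A)$ to
$\CSP(\mathbf B)$ \cite{BOP}. For a prime $\ell$ let $\Lin_\ell$ be the field
$\F_\ell$ with the relations $x+y=z$ and $x=1$. Every linear equation over
$\F_\ell$ has a pp-definition in $\Lin_\ell$, computable from the equation. It
is well known that $\Lin_\ell$ does not pp-construct $K_3$ \cite{BKW}.

A finite structure $\mathbf D$ has {\it bounded width} if the complement of
$\CSP(\mathbf D)$ is defined by a Datalog program. Equivalently, $\mathbf D$
has a complete set of obstructions of bounded treewidth \cite{FV}. We use the
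theorem of Barto and Kozik \cite{BKoz} in the following form, see \cite{BKW}.

\begin{theorem}\label{BK}
A finite structure that does not have bounded width pp-constructs $\Lin_\ell$
for some prime $\ell$.
\end{theorem}

A {\it two-counter machine} has a finite set $S$ of states, including an
initial state $s_0$ and a halting state $s_h$. Its configurations are triples
$(s,a,b)\in S\times\mathbb N\times\mathbb N$. Every state other than $s_h$
carries one instruction, which refers to one of the two counters. It is either
``increment and go to $t$'' or ``if the counter is positive, decrement and go
to $t$; otherwise go to $t'$''. The next theorem is due to Minsky \cite{Min}.

\begin{theorem}\label{Minsky}
There is a two-counter machine for which the set
$$H=\{n:\mbox{the machine halts when started in }(s_0,n,0)\}$$
is many-one equivalent to the halting problem.
\end{theorem}

We fix this machine and the set $H$. Note that the complement of $H$ is not
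recursively enumerable.

\section{Statement of Results}

\subsection{The complexity of a shadow cannot be computed}

\begin{theorem}\label{main}
There are a finitely bounded homogeneous structure $\mathbf W$ of arity four
and a computable sequence $\mathbf B_0,\mathbf B_1,\dots$ of reducts of
$\mathbf W$ with the following properties.
\begin{enumerate}
\item If $n\notin H$, then $\mathbf B_n$ is homomorphically equivalent to a
two-element structure whose relations are linear equations over $\F_2$. In
particular $\CSP(\mathbf B_n)$ is in $\mathrm P$.
\item If $n\in H$, then $\mathbf B_n$ pp-constructs $K_3$, and
$\CSP(\mathbf B_n)$ is $\mathrm{NP}$-complete. Moreover, $\CSP(\mathbf B_n)$
is not a finite union of finite-domain CSPs.
\end{enumerate}
Consequently, the reducts of $\mathbf W$ that do not pp-construct $K_3$ are
not recursively enumerable. If $\mathrm P\neq\mathrm{NP}$, then neither are
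the reducts whose CSP is in $\mathrm P$.
\end{theorem}

The triangle plays no special role. The same construction gives a statement in
the style of Rice's theorem.

\begin{theorem}\label{rice}
Let $\mathcal P$ be a class of templates that contains every template
pp-constructed by one of its members. Suppose that $\mathcal P$ contains
$\Lin_\ell$ for some prime $\ell$, but does not contain all templates. Then
there is a finitely bounded homogeneous structure whose reducts in
$\mathcal P$ are not recursively enumerable.
\end{theorem}

\subsection{Recognizing shadow dualities}

Theorem~\ref{main} shows that one cannot decide whether the CSP of a template
has a finite dual. One may hope for more when the candidate dual is fixed in
advance. For vertex-colored lifts, dualities are governed by trees \cite{KN}.
Here the dividing line is bounded treewidth.

\begin{theorem}\label{dual}
Let $\mathbf D$ be a finite structure. Consider the following two questions
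about a given template $\mathbf B$ in the signature of $\mathbf D$:
$$\mbox{Is }\ \CSP(\mathbf B)\subseteq\CSP(\mathbf D)\,?\qquad\qquad
\mbox{Is }\ \CSP(\mathbf B)=\CSP(\mathbf D)\,?$$
If $\mathbf D$ has bounded width, then both are decidable. Otherwise both are
undecidable.
\end{theorem}

\section{Proofs}

We begin with a standard lemma that lets us build templates from tuples. A
{\it definable set} over $\mathbf M$ is a finite disjoint union of definable
subsets of powers $M^d$, where $d\geq0$. The automorphisms of $\mathbf M$ act
on it, and a relation on it is {\it definable} if it is invariant under this
action.

\begin{lemma}[definable sets]\label{defsets}
\begin{enumerate}
\item The disjoint union of two finitely bounded homogeneous structures with
disjoint signatures, expanded by a unary relation for one of the two parts, is
finitely bounded and homogeneous.
\item Let $\mathbf M$ be finitely bounded and homogeneous, of arity at most
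$k$, where $k\geq2$. Let $V$ be a non-empty definable set over $\mathbf M$.
Then $V$ carries a finitely bounded homogeneous structure $\mathbf W$, of
arity at most $k$, in which all definable relations on $V$ have
quantifier-free definitions. The presentation of $\mathbf W$ and these
definitions are computable.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is immediate. For the second, use the first part to adjoin
finitely many named points to $\mathbf M$. With these as tags and as padding,
we may assume that $V\subseteq M^d$ for a single $d\g 1$. Let $R$ be equality
or an $r$-ary relation of $\mathbf M$, and let $j_1,\dots,j_r\leq d$. We give
$\mathbf W$ the relation
$$\{(v^1,\dots,v^r)\in V^r : R(v^1_{j_1},\dots,v^r_{j_r})\}.$$
An isomorphism between finite substructures of $\mathbf W$ induces an
isomorphism between their sets of coordinates. The latter extends to an
automorphism of $\mathbf M$. This proves homogeneity and the claim about
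definable relations.

Let $m$ be the bound in the presentation of $\mathbf M$. Suppose that all
substructures of a finite structure $\mathbf A$ with at most $\max(2k,m)$
points embed into $\mathbf W$. On the set $A\times\{1,\dots,d\}$ of formal
coordinates, the relations that stand for equality define an equivalence. It
is respected by the other relations. Both facts involve at most $2k$ points of
$A$. The quotient embeds into $\mathbf M$, because any $m$ of its elements are
coordinates of at most $m$ points of $A$. This gives a map $A\to M^d$ that
preserves and reflects all relations. The map has its values in $V$ and is
injective, as one sees on single points and on pairs. \qed
\end{proof}

\subsubsection*{Two trees.}
Fix a prime $\ell$. The reader interested only in Theorem~\ref{main} may take
$\ell=2$. The following structure is that of \cite{CFKP}, with $\ell$-ary in
place of binary branching and with an added height.

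A {\it height} is a non-negative rational number. An {\it arc} is a pair
$(p,q)$ of heights with $p>q$. We order the arcs in two ways, red and blue:
\begin{align*}
(p,q)<_r(p',q') &\iff p<p',\ \mbox{ or }\ p=p'\mbox{ and }q<q',\\
(p,q)<_b(p',q') &\iff p<p',\ \mbox{ or }\ p=p'\mbox{ and }q>q'.
\end{align*}
A {\it word} is a finitely supported function from the arcs to $\F_\ell$. For
distinct words $x,x'$, let $\delta_r(x,x')$ be the $<_r$-least arc at which
they differ. Define $\delta_b(x,x')$ in the same way from $<_b$. A {\it cell}
is a triple $(p,x,y)$ consisting of a height and two words. Let $C$ be the set
of cells.

For cells $z=(p,x,y)$ and $z'=(p',x',y')$ define heights $\lambda_i(z,z')$ by
$$\lambda_0=0,\qquad\lambda_1=p,\qquad
(\lambda_2,\lambda_3)=\delta_r(x,x'),\qquad
(\lambda_4,\lambda_5)=\delta_b(y,y').$$
Here $\lambda_2,\lambda_3$ are undefined if $x=x'$, and $\lambda_4,\lambda_5$
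are undefined if $y=y'$. The structure $\mathbf C$ has domain $C$. For all
$0\leq i,j\leq5$ it has a relation of arity four, which holds on $(z,z',u,u')$
if $\lambda_i(z,z')$ and $\lambda_j(u,u')$ are both defined and
$\lambda_i(z,z')\leq\lambda_j(u,u')$.

\begin{lemma}\label{cells}
The structure $\mathbf C$ is homogeneous and finitely bounded.
\end{lemma}

\begin{proof}
We follow \cite{CFKP}. Let $\varphi$ be an isomorphism between finite
substructures. The assignment
$\lambda_i(z,z')\mapsto\lambda_i(\varphi z,\varphi z')$ is an order-preserving
bijection between two finite sets of heights, and it fixes $0$. Extend it to
an order automorphism of the heights. This automorphism preserves both orders
on arcs, so it induces an automorphism of $\mathbf C$. After composing
$\varphi$ with its inverse, we may assume that $\varphi$ preserves the value
of every $\lambda_i$. Then $\varphi(p,x,y)=(p,\sigma x,\tau y)$, where
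$\sigma$ and $\tau$ are finite partial injections of words that preserve
$\delta_r$ and $\delta_b$, respectively.

Let $\Delta$ be the union of the supports of all words in the domain or range
of $\sigma$. View $\F_\ell^\Delta$ as the set of leaves of a complete
$\ell$-ary tree, with levels ordered by $<_r$. Then $\sigma$ gives an
isomorphism between two subtrees, and this extends to an automorphism of the
whole tree. Apply that automorphism to the coordinates in $\Delta$ and leave
the other coordinates alone. We obtain a permutation of all words that extends
$\sigma$ and preserves $\delta_r$. Extend $\tau$ in the same way. Together the
two permutations give an automorphism of $\mathbf C$ extending $\varphi$.

Now let $\mathbf A$ be a finite structure all of whose substructures with at
most $\max(6,\ell+1)$ points embed into $\mathbf C$. Its relations specify
which formal terms $\lambda_i(a,a')$ are defined, and they compare the defined
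terms. This comparison is a total preorder, since three terms involve at most
six points. Assign heights to the terms in accordance with the preorder,
giving the value $0$ to $\lambda_0$. Every $a\in A$ thus receives a height
$p_a$.

The condition ``$\lambda_2(a,a')$ is undefined'' is an equivalence on $A$. For
two distinct classes, the values of $\lambda_2,\lambda_3$ form an arc
$d(a,a')$ that depends only on the unordered pair of classes. For three
distinct classes, $d(a,a'')$ is at least the $<_r$-minimum of $d(a,a')$ and
$d(a',a'')$. No $\ell+1$ classes have the same value of $d$ on all their
pairs. Each of these facts can be read off a small substructure.

We assign words to the classes recursively. A single class gets the zero word.
Given several classes, let $e$ be the $<_r$-least value of $d$ among them.
Group two classes together if their value of $d$ exceeds $e$. This is a
partition into at least two and at most $\ell$ groups. Realize each group by
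words supported above $e$, and then give different groups different digits at
$e$. We obtain words $x_a$ on which $\delta_r$ agrees with $d$. Words $y_a$
are obtained in the same way from $\lambda_4,\lambda_5$ and $<_b$. The map
$a\mapsto(p_a,x_a,y_a)$ preserves and reflects all relations. It is injective
because two-point substructures of $\mathbf A$ embed into $\mathbf C$. \qed
\end{proof}

\subsubsection*{Counters.}
Let $e=(p,q)$ be an arc. Let $X$ and $Y$ be sets of $\ell$ words each, such
that $\delta_r(x,x')=e$ for all distinct $x,x'\in X$ and $\delta_b(y,y')=e$
for all distinct $y,y'\in Y$. We call $Q=\{p\}\times X\times Y$ a {\it
square}. Every cell in $\{q\}\times X\times Y$ is a {\it foot} of $Q$. The
statement that $\ell^2$ given cells enumerate a square, and that a further
cell is a foot of it, only compares values of the $\lambda_i$. So it is
definable in $\mathbf C$.

The next lemma is the heart of the paper. It says that summing over a square
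decrements a counter.

\begin{lemma}[decrement]\label{decrement}
There are functions $f_0,f_1,\ldots:C\to\F_\ell$ with the following
properties.
\begin{enumerate}
\item At each cell only finitely many $f_m$ are non-zero.
\item If $z$ has height $0$, then $f_0(z)=1$ and $f_m(z)=0$ for $m\geq1$.
\item If $z$ is a foot of a square $Q$, then
$$\sum_{u\in Q}f_0(u)=0\qquad\mbox{and}\qquad
\sum_{u\in Q}f_{m+1}(u)=f_m(z)\quad\mbox{for all }m\geq0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_m(p,x,y)$ be the number, modulo $\ell$, of chains
$p=p_m>\dots>p_0=0$ such that $x$ and $y$ both take the value $1$ on each of
the arcs $(p_i,p_{i-1})$. Words have finite support, so this number is finite
and (1) holds. Property (2) is clear. The cells of a square have positive
height, so $f_0$ vanishes on them. It remains to prove the last identity.

Let $Q=\{p\}\times X\times Y$ belong to the arc $e=(p,q)$, and let
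$z=(q,x_0,y_0)$ be a foot. Sorting the chains by their first arc gives
$$f_{m+1}(p,x,y)=\sum_{t<p}\,[x(p,t)=1]\,[y(p,t)=1]\,f_m(t,x,y),$$
where the brackets are indicators. For $t<p$, the value $f_m(t,x,y)$ depends
only on the digits of $x$ and $y$ at arcs whose first entry is smaller than
$p$. These arcs precede $e$ in both orders. Hence $f_m(t,x,y)=f_m(t,x_0,y_0)$
for all $(x,y)\in X\times Y$, and
$$\sum_{u\in Q}f_{m+1}(u)=\sum_{t<p}N_X(t)\,N_Y(t)\,f_m(t,x_0,y_0).$$
Here $N_X(t)$ is the number of $x\in X$ with $x(p,t)=1$, and $N_Y(t)$ is
defined likewise.

If $t<q$, then $(p,t)<_re$. All words of $X$ then agree at $(p,t)$, so
$N_X(t)$ is $0$ or $\ell$. If $t>q$, then $(p,t)<_be$, so $N_Y(t)$ is $0$ or
$\ell$. In both cases the term vanishes in $\F_\ell$. Finally, the $\ell$
words of $X$ take pairwise different values at $e$, and so do those of $Y$.
Thus $N_X(q)=N_Y(q)=1$, and the sum equals $f_m(z)$. \qed
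\end{proof}

We define certain tuples of cells by induction. A {\it $0$-block} consists of
one cell of height $0$. An {\it $(n+1)$-block} arises from an $n$-block by
replacing each entry $z$ by an enumeration of some square with foot $z$. So an
$n$-block has $\ell^{2n}$ entries. The set of $n$-blocks is definable in
$\mathbf C$ by a formula computable from $n$. Induction on $n$, using
Lemma~\ref{decrement}, shows that for every $n$-block $U$
\begin{equation}\label{blocksum}
\sum_{u\in U}f_m(u)=\begin{cases}1&\mbox{if }m=n,\\0&\mbox{otherwise.}\end{cases}
\end{equation}

We also fix one particular block of each size. Let $e_i$ be the arc $(i,i-1)$.
Let $U_n$ be the set of all cells $(n,x,y)$ with $x$ and $y$ supported in
$\{e_1,\dots,e_n\}$. For $z=(n,x,y)\in U_n$, let $Q_z$ be the set of those
cells of $U_{n+1}$ whose two words agree with $x$ and $y$ outside $e_{n+1}$.
Then $Q_z$ is a square with foot $z$, and
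\begin{equation}\label{partition}
\mbox{the squares $Q_z$, for $z\in U_n$, partition $U_{n+1}$.}
\end{equation}
In particular $U_n$, suitably enumerated, is an $n$-block.

\subsubsection*{The machine as a linear system.}
For each $n$ we write down an infinite system $\Sigma_n$ of linear equations
over $\F_\ell$. Its unknowns are $g(s,z,z')$, for $s\in S$ and $z,z'\in C$.
The cell $z$ belongs to the first counter and $z'$ to the second. In the first
three schemes below, $s$ is a state whose instruction refers to the first
counter, $z'$ is an arbitrary cell, and $Q$ is an arbitrary square.

If the instruction at $s$ is ``increment and go to $t$'', we require
\begin{equation}\label{inc}
\sum_{u\in Q}g(t,u,z')=g(s,z,z')\qquad\mbox{for each foot $z$ of $Q$.}
\end{equation}
If it is ``if positive, decrement and go to $t$; otherwise go to $t'$'', we
require
\begin{align}
\sum_{u\in Q}g(s,u,z')&=g(t,z,z')&&\mbox{for each foot $z$ of $Q$,}\label{dec}\\
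g(s,z,z')&=g(t',z,z')&&\mbox{for each $z$ of height $0$.}\label{zero}
\end{align}
Instructions for the second counter give the same equations with the roles of
the two cells exchanged. Finally, we require
\begin{align}
g(s_h,z,z')&=0&&\mbox{for all cells $z,z'$,}\label{halt}\\
\sum_{u\in U}g(s_0,u,z')&=1&&\mbox{for each $n$-block $U$ and each $z'$ of height $0$.}\label{start}
\end{align}

\begin{lemma}[simulation]\label{simulation}
If $n\notin H$, then $\Sigma_n$ has a solution. If $n\in H$, then some finite
subsystem of $\Sigma_n$ has none.
\end{lemma}

\begin{proof}
Let $n\notin H$. Put $\beta(s,a,b)=1$ if the machine runs forever from
$(s,a,b)$, and $\beta(s,a,b)=0$ otherwise. A configuration and its successor
have the same value of $\beta$. Define
$$g(s,z,z')=\sum_{a,b\geq0}\beta(s,a,b)\,f_a(z)\,f_b(z').$$
The sum is finite by Lemma~\ref{decrement}(1). By Lemma~\ref{decrement}(3),
for every state $s$, every square $Q$ and every foot $z$ of $Q$,
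$$\sum_{u\in Q}g(s,u,z')=\sum_{a,b\geq0}\beta(s,a+1,b)\,f_a(z)\,f_b(z').$$
So (\ref{inc}) follows from $\beta(t,a+1,b)=\beta(s,a,b)$, and (\ref{dec})
follows from $\beta(s,a+1,b)=\beta(t,a,b)$. By Lemma~\ref{decrement}(2),
equation (\ref{zero}) follows from $\beta(s,0,b)=\beta(t',0,b)$. The second
counter is symmetric. Equation (\ref{halt}) holds because $\beta$ vanishes on
halting configurations. By (\ref{blocksum}), the left side of (\ref{start})
equals $\beta(s_0,n,0)$, which is $1$.

Now let $n\in H$. For any assignment $g$ put
$$\gamma(s,a,b)=\sum_{z\in U_a}\sum_{z'\in U_b}g(s,z,z').$$
Consider one step of the run from $(s_0,n,0)$, say on the first counter. If it
is an increment from $(s,a,b)$, add up the equations (\ref{inc}) for the
squares $Q_z$ with foot $z\in U_a$ and for all $z'\in U_b$. By
(\ref{partition}) the result is $\gamma(t,a+1,b)=\gamma(s,a,b)$. If it is a
decrement from $(s,a+1,b)$, the same sum of equations (\ref{dec}) gives
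$\gamma(s,a+1,b)=\gamma(t,a,b)$. If it is a zero test from $(s,0,b)$, the
equations (\ref{zero}) give $\gamma(s,0,b)=\gamma(t',0,b)$.

Thus finitely many equations force $\gamma$ to be constant along the run. But
(\ref{start}) says that $\gamma$ is $1$ at the beginning, and finitely many
equations (\ref{halt}) say that it is $0$ at the end. \qed
\end{proof}

Every equation of $\Sigma_n$ has one of the four shapes
$$v_1+\dots+v_{\ell^2}=v,\qquad v=v',\qquad v=0,\qquad
v_1+\dots+v_{\ell^{2n}}=1.$$
Let $\mathbf L_n$ be the structure on $\F_\ell$ with these four relations. Let
$\mathbf E_n$ be the structure on $S\times C\times C$ in the same signature,
whose relations list the tuples of unknowns in the equations of each shape.
The relations of $\mathbf E_n$ are definable over $\mathbf C$, by formulas
computable from $n$. Homomorphisms $\mathbf E_n\to\mathbf L_n$ are exactly the
solutions of $\Sigma_n$. So Lemma~\ref{simulation} says
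\begin{equation}\label{key}
\mathbf E_n\to\mathbf L_n\iff n\notin H.
\end{equation}

The next lemma turns this into a statement about complexity. We place an
arbitrary template next to $\mathbf E_n$, in such a way that primitive
positive formulas can detect it only if $\mathbf E_n\not\to\mathbf L_n$.

\begin{lemma}[switch]\label{switch}
Let $\mathbf X$ be a reduct of a finitely bounded homogeneous structure of
arity at most $k$. There are a finitely bounded homogeneous structure
$\mathbf W$, of arity at most $\max(4,k)$, and a computable sequence of
reducts $\mathbf B_n$ of $\mathbf W$ with the following properties.
\begin{enumerate}
\item If $n\notin H$, then $\mathbf B_n$ is homomorphically equivalent to a
structure on $\F_\ell$ whose relations are linear equations.
\item If $n\in H$, then $\mathbf B_n$ pp-constructs $\mathbf X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mathbf X$ and $\mathbf E_n$ have disjoint signatures and
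disjoint domains. Let $P=(S\times C\times C)\cup X$. The domain of
$\mathbf B_n$ is the disjoint union of $P$ and $\F_\ell$. It has three kinds
of relations.
\begin{itemize}
\item A symbol $R$ of $\mathbf E_n$ is interpreted as
$R^{\mathbf E_n}\cup R^{\mathbf L_n}$.
\item An $r$-ary symbol $R$ of $\mathbf X$ is interpreted as
$R^{\mathbf X}\cup\F_\ell^{\,r}$.
\item A new symbol $\sim$ is interpreted as the equivalence whose two classes
are $P$ and $\F_\ell$.
\end{itemize}
Take the disjoint union of $\mathbf C$ and the structure of which $\mathbf X$
is a reduct. The domain of $\mathbf B_n$ is a definable set over it, and does
not depend on $n$. The relations of $\mathbf B_n$ are definable, uniformly in
$n$. So Lemmas~\ref{defsets} and \ref{cells} provide one structure $\mathbf W$
of which all $\mathbf B_n$ are computable reducts.

Let $\mathbf A_n$ be the substructure of $\mathbf B_n$ on $\F_\ell$. It is
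$\mathbf L_n$ together with some full relations, and a full relation is given
by the equation $0=0$.

Suppose that $n\notin H$. Map $S\times C\times C$ to $\F_\ell$ by a solution
of $\Sigma_n$, map $X$ to $0$, and fix $\F_\ell$ pointwise. This is a
retraction of $\mathbf B_n$ onto $\mathbf A_n$, which proves (1).

Suppose that $n\in H$. By Lemma~\ref{simulation}, $\mathbf E_n$ has a finite
substructure $\mathbf O$ with $\mathbf O\not\to\mathbf L_n$. Let $\psi(v)$ be
the pp-formula saying that there is a homomorphism from $\mathbf O$, in the
signature of $\mathbf E_n$, all of whose values are $\sim$-equivalent to $v$.
If $v\in P$, then the inclusion map witnesses $\psi(v)$. If $v\in\F_\ell$,
then a witness would be a homomorphism $\mathbf O\to\mathbf L_n$. Hence $\psi$
defines $P$.

For each symbol $R$ of $\mathbf X$, the pp-formula
$R(v_1,\dots,v_r)\wedge\psi(v_1)\wedge\dots\wedge\psi(v_r)$ therefore defines
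$R^{\mathbf X}$ in $\mathbf B_n$. The resulting pp-power is $\mathbf X$
together with isolated points, so it is homomorphically equivalent to
$\mathbf X$. \qed
\end{proof}

\begin{proof}[of Theorem \ref{main}]
Apply Lemma~\ref{switch} with $\ell=2$. For $\mathbf X$ take the disjoint
union of $K_3$ and $(\Q,<)$, with a separate relation symbol for each. This is
a reduct of a finitely bounded homogeneous structure of arity two. Statement
(1) follows, since linear systems are solvable in polynomial time.

Let $n\in H$. Then $\mathbf B_n$ pp-constructs both $K_3$ and $(\Q,<)$. Its
CSP is NP-hard and lies in NP. Suppose that
$\CSP(\mathbf B_n)=\bigcup_i\CSP(\mathbf D_i)$ for finitely many finite
structures $\mathbf D_i$. The class $\CSP(\mathbf B_n)$ is closed under
disjoint unions. So it equals one of the classes $\CSP(\mathbf D_i)$:
otherwise choose a member outside each of them, and take the union of these
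members. Then $\mathbf B_n$ is homomorphically equivalent to $\mathbf D_i$,
and the finite structure $\mathbf D_i$ pp-constructs $(\Q,<)$. This is
impossible, since $(\Q,<)$ is not homomorphically equivalent to a finite
structure. This proves (2).

For $n\notin H$ the structure $\mathbf B_n$ is pp-constructed by $\Lin_2$, so
it does not pp-construct $K_3$. An enumeration of either of the two sets in
the last part of the theorem would thus enumerate the complement of $H$. \qed
\end{proof}

\begin{proof}[of Theorem \ref{rice}]
Apply Lemma~\ref{switch} with the given prime $\ell$ and a template
$\mathbf X\notin\mathcal P$. If $n\notin H$, then $\Lin_\ell$ pp-constructs
$\mathbf B_n$, so $\mathbf B_n\in\mathcal P$. If $n\in H$, then $\mathbf B_n$
pp-constructs $\mathbf X$, so $\mathbf B_n\notin\mathcal P$. \qed
\end{proof}

\begin{proof}[of Theorem \ref{dual}]
The first question asks whether $\mathbf B\to\mathbf D$. The second asks in
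addition whether $\mathbf D\to\mathbf B$. This additional condition is always
decidable, because $\mathbf D$ is finite.

Suppose that $\mathbf D$ has bounded width, and fix a Datalog program for the
complement of $\CSP(\mathbf D)$. Derivations are finite. So the program
derives its goal on $\mathbf B$ if and only if it does so on a finite
substructure, that is, if and only if $\mathbf B\not\to\mathbf D$. We can run
the program on $\mathbf B$ symbolically. At every stage the derived relations
are definable, and the next stage is computed by quantifier elimination. There
are finitely many definable relations of each arity, so the iteration stops,
and we can recognize when it does. Both questions are therefore decidable.

Suppose that $\mathbf D$ does not have bounded width. By Theorem~\ref{BK},
some pp-power $\mathbf D'$ of $\mathbf D$, with domain $D^k$, is
homomorphically equivalent to $\Lin_\ell$ for a prime $\ell$. Take
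pp-definitions of the relations of $\mathbf L_n$ in $\Lin_\ell$ and evaluate
them in $\mathbf D'$. Homomorphisms preserve pp-formulas. So we obtain a
pp-power $\mathbf D_n$ of $\mathbf D$ that is homomorphically equivalent to
$\mathbf L_n$. Its relations $R$ are given by pp-formulas $\psi_R$ over
$\mathbf D$, computable from $n$. By (\ref{key}), we have
$\mathbf E_n\to\mathbf D_n$ if and only if $n\notin H$.

We now perform the usual gadget replacement on $\mathbf E_n$. Take $k$ points
for each element of $\mathbf E_n$. For each tuple in a relation $R$ of
$\mathbf E_n$, take new points for the quantified variables of $\psi_R$, and
impose the atoms of $\psi_R$ on the corresponding points. The set $V$ of all
these points is a definable set over $\mathbf C$. Let $\approx$ be the
equivalence on $V$ generated by the imposed equalities. It is definable. We
can compute it by composing their reflexive symmetric closure with itself
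until nothing changes.

Let $\mathbf G_n$ be the structure on $V$, in the signature of $\mathbf D$, in
which a tuple satisfies a relation if it is coordinatewise
$\approx$-equivalent to a tuple on which that relation was imposed. A
homomorphism $\mathbf E_n\to\mathbf D_n$ exists exactly when there is a
homomorphism $\mathbf G_n\to\mathbf D$ that is constant on the classes of
$\approx$. Any homomorphism $\mathbf G_n\to\mathbf D$ can be made constant on
the classes, by using its value at one representative of each. Hence
$\mathbf G_n\to\mathbf D$ if and only if $n\notin H$.

Let $\mathbf B$ be the disjoint union of $\mathbf G_n$ and $\mathbf D$. By
Lemma~\ref{defsets} it is a template, computable from $n$. Always
$\mathbf D\to\mathbf B$, while $\mathbf B\to\mathbf D$ if and only if
$n\notin H$. So both questions are undecidable. \qed
\end{proof}

\section{Applications}

\subsection{Definability and cores}

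Bodirsky, Pinsker and Tsankov \cite{BPT} proved that primitive positive and
existential positive definability are decidable for reducts of finitely
bounded homogeneous ordered Ramsey structures. The Ramsey assumption cannot be
removed.

\begin{corollary}
There is a finitely bounded homogeneous structure $\mathbf W$ with a definable
unary relation $P$ such that it is undecidable whether $P$ is pp-definable in
a given reduct of $\mathbf W$. The same holds for existential positive
definability.
\end{corollary}

\begin{proof}
Use $\mathbf W$, $\mathbf B_n$ and $P$ from the proof of Lemma~\ref{switch}.
If $n\in H$, then $P$ is pp-definable in $\mathbf B_n$. If $n\notin H$, then
an endomorphism of $\mathbf B_n$ maps $P$ into its complement, so $P$ has no
existential positive definition. \qed
\end{proof}

Similarly, the core of a template is computable in the presence of a finitely
bounded Ramsey expansion \cite{FP}. In general Theorem~\ref{main} shows that
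one cannot even tell a core with at most two points from an infinite one.

\subsection{Graphs and digraphs}

The graph $K_2$ has bounded width and $K_3$ does not. So by
Theorem~\ref{dual}, one can decide whether a graph given as a template is
$2$-colorable, but not whether it is $3$-colorable. For graphs definable over
$(\Q,<)$ both questions are decidable \cite{KKOT}.

As in \cite{KN}, one binary relation is enough for the main theorem, provided
that the homogeneous structure is allowed to vary.

\begin{corollary}
There is a computable sequence of templates, all of them digraphs, whose CSP
is in $\mathrm P$ for $n\notin H$ and is $\mathrm{NP}$-complete for $n\in H$.
\end{corollary}

\begin{proof}
We apply the construction of Bul\'{\i}n, Deli\'c, Jackson and Niven
\cite{BDJN}. Let $\mathbf B=(B;R)$ with $\emptyset\neq R\subseteq B^k$. For
$J\subseteq\{1,\dots,k\}$, let $Z_J$ be the oriented path made of a forward
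arc, then $k$ segments, and then another forward arc. Segment $i$ is a forward
arc if $i\in J$. Otherwise it is a zigzag: forward, backward, forward. The
digraph $\mathcal D(\mathbf B)$ is obtained by joining each $a\in B$ to each
$r\in R$ by a new copy of $Z_{\{i:\,r_i=a\}}$. For finite $\mathbf B$, the
CSPs of $\mathbf B$ and $\mathcal D(\mathbf B)$ are polynomially equivalent
\cite{BDJN}.

Two further properties hold for arbitrary $\mathbf B$. First, a zigzag folds
onto an arc. So $\mathbf B\to\mathbf B'$ implies
$\mathcal D(\mathbf B)\to\mathcal D(\mathbf B')$.

Second, $\mathcal D(\mathbf B)$ pp-constructs $\mathbf B$. Its vertices lie on
levels $0,\dots,k+2$, and every arc goes up by one level. A homomorphism from
$Z_{\{i\}}$ must preserve levels. It therefore maps into a single copy of some
$Z_J$, with ends going to ends. The part of $Z_{\{i\}}$ before segment $i$
stays on levels at most $i$, and the part after it stays on levels at least
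$i+1$. The images of these parts can be joined by one arc only if segment $i$
of $Z_J$ is not a zigzag. Hence such a homomorphism exists if and only if
$i\in J$. It follows that $R(a_1,\dots,a_k)$ is defined by the pp-formula
saying that, for some vertex $r$ and for every $i$, a homomorphic image of
$Z_{\{i\}}$ leads from $a_i$ to $r$.

Now take the structures $\mathbf B_n$ of Theorem~\ref{main}. Their relations
are non-empty, and we replace them by their product. This changes neither the
pp-definable relations nor the retractions. By Lemma~\ref{defsets},
$\mathcal D(\mathbf B_n)$ is a template computable from $n$. For $n\notin H$
it is homomorphically equivalent to $\mathcal D(\mathbf A)$ for a finite
structure $\mathbf A$ whose CSP is in P. For $n\in H$ it pp-constructs $K_3$.
\qed
\end{proof}

\subsection{The exact degree of the classification problem}

If the conjecture is true, then our lower bound is the best possible. The
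reason is the one behind Ladner's diagonalization \cite{Lad}: both sides of a
dichotomy are witnessed by single machines.

\begin{proposition}\label{degree}
Let $\mathbf W$ be as in Theorem~\ref{main}. Suppose that
$\mathrm P\neq\mathrm{NP}$ and that the CSP of every reduct of $\mathbf W$ is
in $\mathrm P$ or $\mathrm{NP}$-complete. Then the set of reducts whose CSP is
in $\mathrm P$ is Turing equivalent to the halting problem.
\end{proposition}

\begin{proof}
Theorem~\ref{main} gives one reduction. For the other, note that membership in
$\CSP(\mathbf B)$ is decidable uniformly in $\mathbf B$. So an oracle for the
halting problem tells us whether a given machine with a polynomial clock
solves $\CSP(\mathbf B)$. It also tells us whether that machine reduces
$3$-colorability to $\CSP(\mathbf B)$. Run through all such machines until one
of the two answers is positive. By assumption this happens, and only one of
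the two kinds of positive answer can occur. \qed
\end{proof}

\section{Summary and Future Work}

Finitely many forbidden lifts with amalgamation may be too weak to express
every problem in NP. We have shown that they are strong enough to hide a
machine. Unless $\mathrm P=\mathrm{NP}$, no algorithm finds the complexity of
their shadows. Unconditionally, no algorithm recognizes their dualities beyond
bounded width. A proof of the Bodirsky--Pinsker conjecture therefore cannot
proceed by finding, in every tractable template, a finite certificate of
tractability that an algorithm can check.

The conjecture itself remains open. Proposition~\ref{degree} suggests one way
to attack it: assuming $\mathrm P\neq\mathrm{NP}$, it would fail if the
tractable templates were not decidable relative to the halting problem.

Our tractable templates are easy because they retract onto a small part, and
it is this retraction that cannot be found. Is the tractability criterion
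decidable when the template is promised to be a model-complete core? Our
homogeneous structure has arity four, and it would be interesting to know what
happens in arity two. Finally, Theorem~\ref{rice} does not apply to properties
that exclude all linear equations. The most natural of these is solvability of
the CSP in Datalog. We do not know whether it is decidable.

\end{document}
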